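\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

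\begin{document}

\title[Acriticality in finite-dimensional families]{Acriticality in
Finite-Dimensional Families of Quasiperiodic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Avila's global theory, an analytic one-frequency Schr\"odinger operator
has no critical energies if its potential is typical in the
infinite-dimensional space of all analytic functions. We prove
finite-dimensional versions of this theorem. For every irrational frequency
and every $d$, Lebesgue almost every quotient of two trigonometric
polynomials of degree $d$ is an acritical potential. So is almost every
trigonometric polynomial of degree two, and the generalized Harper model of
Soukoulis and Economou is acritical for almost every pair of couplings. For
trigonometric polynomials of degree $d\ge3$ we obtain a partial result: almost
surely the acceleration of a critical energy lies strictly between $d/2$ and
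$d$.

There is no smallness assumption, and no formula for the Lyapunov exponent is
used. We reduce the linearized conjugacy equation to finitely many dimensions,
and continue the critical locus in complex parameter space to potentials at
which the reduced equation can be solved explicitly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

This paper is about the \emph{absence of critical energies} for the operators
\begin{equation}\label{sch}
(H_{v,\alpha,\theta}\phi)_n=\phi_{n+1}+\phi_{n-1}+v(\theta+n\alpha)\phi_n,
\qquad v\in C^\omega(\T,\R),\quad \alpha\in\R\setminus\Q,
\end{equation}
when $v$ ranges over a family with finitely many parameters.

Global theory \cite{A} sorts the spectrum of \eqref{sch} into subcritical,
critical and supercritical energies. An operator without critical energies is
called \emph{acritical}. Acriticality is an open condition. It means that the
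metallic and insulating parts of the spectrum are separated by finitely many
gaps. The main theorem of \cite{A} states that, for each irrational $\alpha$,
a measure-theoretically typical analytic potential is acritical.

Typicality in that theorem refers to perturbations with infinitely many
independent Fourier coefficients. A concrete model has finitely many
parameters and is a negligible subset of the space of potentials, so the
theorem leaves open whether almost every member of the model is acritical.
To our knowledge this question was open already for
$v=2\lambda_1\cos2\pi x+2\lambda_2\cos4\pi x$, the model in which Soukoulis
and Economou \cite{SE} studied mobility edges in 1982.

We answer it for this model, and for the rational potentials of every fixed
degree.

\subsection{Main results}

Potentials are real valued, and \emph{almost every} refers to Lebesgue measure
on their coefficients.

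\begin{Theorem}\label{t1}
Let $\alpha\in\R\setminus\Q$ and $d\ge1$. For almost every pair $P,Q$ of
trigonometric polynomials of degree at most $d$ with $Q>0$, the operator
$H_{P/Q,\alpha,\theta}$ is acritical. The same is true within the class of
even $P,Q$.
\end{Theorem}

\begin{Theorem}\label{t2}
Let $\alpha\in\R\setminus\Q$. The operator $H_{v,\alpha,\theta}$ is acritical
for almost every trigonometric polynomial $v$ of degree at most two. It is
also acritical for
\begin{equation}\label{SE}
v(x)=2\lambda_1\cos2\pi x+2\lambda_2\cos4\pi x
\end{equation}
and almost every $(\lambda_1,\lambda_2)\in\R^2$.
\end{Theorem}

The exceptional sets are closed, since acriticality is open. Combining these
theorems with the known description of the two non-critical regimes gives the
following.

\begin{Corollary}\label{c1}
Let $\alpha$ be Diophantine. For almost every $v$ in each of the families
above, the spectrum is a disjoint union of compact sets $\Sigma_-$ and
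$\Sigma_+$, one of which may be empty. For almost every $\theta$, the operator
has purely absolutely continuous spectrum on $\Sigma_-$ and Anderson
localization on $\Sigma_+$. In particular there are finitely many
metal--insulator transitions, and each takes place across a gap.
\end{Corollary}

We do not settle the question for trigonometric polynomials of degree
$d\ge3$, where a range of accelerations remains (Theorem~\ref{t3}). Nor do we
treat a single line $\lambda\mapsto\lambda v$.

\subsection{Historical background and main difficulties}

\subsubsection{The critical locus}

Avila's proof has two parts. First, critical cocycles of a given acceleration
lie locally in the zero set of an analytic function $h$. Second, they have
measure zero \emph{inside} this hypersurface. The first part limits the number
of critical energies of a typical operator. The second is needed to remove
them altogether, because the line $E\mapsto E-v$ can cross the hypersurface in
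a stable way.

For the second part Avila proves that $dh$ is indefinite. Hence some positive
function is tangent to the hypersurface. In that direction the cocycles form a
monotonic family, to which the generalized Kotani theory of Avila and
Krikorian \cite{AK} applies.

\subsubsection{Explicit families}

For the almost Mathieu operator $h=\ln|\lambda|$. The function $h$ is also
explicit for the model of Ganeshan, Pixley and Das Sarma \cite{GPS}, whose
potential is an even rational function of degree one. Its mobility edge was
established by Wang, Xia, You, Zheng and Zhou \cite{WXYZZ}. In these cases the
acceleration equals the degree, and $h$ can be read off at infinity. No such
formula is available when the acceleration is smaller than the degree, as
happens for \eqref{SE}. For general trigonometric potentials, Marx, Shou and
Wellens \cite{MSW} gave a sufficient condition for subcriticality.

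\subsubsection{The missing direction}

The positive function provided by indefiniteness need not be tangent to a
prescribed family. Inside the family one has to prove that monotonic
directions exist at almost every critical point. Two things stand in the way.
Monotonicity is an inequality, so it cannot be propagated by analytic
continuation. Moreover, $h$ is defined only where a certain slope of the
complexified Lyapunov exponent is present, and it is not clear that a given
piece of $\{h=0\}$ is connected to any point at which one can compute.

\subsection{Setup and definitions}

Let $\T=\R/\Z$ and $e_m(x)=e^{2\pi imx}$, and let $\cP_d$ be the complex span
of $\{e_m:|m|\le d\}$. For $0\le r\le d$ and $d\ge1$ put
\[
\cR_{d,r}=\Bigl\{(P,Q)\in\cP_d\times\cP_r:\ P,Q\text{ real on }\T,\ Q>0,\
\int_\T Q=1\Bigr\},
\]
and let $\cR^{\ev}_{d,r}$ consist of the even pairs. These are open subsets of
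real affine spaces of dimensions $2d+2r+1$ and $d+r+1$. We write $\cF$ for
either one and $N$ for its dimension.

For an analytic $SL(2,\C)$-valued $A$ set
\[
L_y(A)=\lim_{n\to\infty}\frac1n\int_\T
\ln\|A(x+iy+(n-1)\alpha)\cdots A(x+iy)\|\,dx .
\]
The \emph{acceleration} is the right derivative of $L_y/2\pi$ at $y=0$. A real
cocycle is \emph{critical} if $L_0=0$ and its acceleration is positive. To
$z=(P,Q)$ we attach
\[
A_z=\begin{pmatrix}u&-1\\1&0\end{pmatrix},\qquad u=P/Q,
\]
and we write $L_y(z)=L_y(A_z)$. An energy $E$ is critical for $v=P/Q$ if the
cocycle attached to $(EQ-P,Q)\in\cF$ is critical.

\subsection{Acriticality results}

Theorems \ref{t1} and \ref{t2} are the cases $r=d$ and $(d,r)=(2,0)$ of the
following.

\begin{Theorem}\label{t3}
Let $\alpha\in\R\setminus\Q$. For almost every $(P,Q)\in\cF$, the acceleration
$k$ of any critical energy of $H_{P/Q,\alpha,\theta}$ satisfies
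\[
\max\{r,d/2\}<k<d .
\]
In particular, almost every operator in $\cF$ is acritical if $r\ge d-1$ or
$d\le2$.
\end{Theorem}

\subsection{Structural results}

Let $\cC_k\subset\cF$ be the set of $z$ for which $A_z$ is critical with
acceleration $k$.

\begin{Theorem}\label{t4}
If $1\le k\le\max\{r,d/2\}$, then $\cC_k$ has zero $(N-1)$-dimensional
Hausdorff measure.
\end{Theorem}

\section{Main ideas}

The overall scheme, which is to find monotonic directions in $\{h=0\}$, is
that of \cite{A}. To carry it out in a fixed family we use three ingredients.

\begin{enumerate}
\item \emph{An algebraic obstruction to monotonicity.} We ask only that a
direction be monotonic after an infinitesimal conjugacy. If there is no such
direction, the Hahn--Banach theorem yields an invariant matrix measure, as in
Sullivan's theory of cycles \cite{Su}. Subtracting a multiple of $dh$ gives a
nonzero functional that kills all coboundaries and all tangent vectors of the
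family. We call such a parameter \emph{degenerate}. This condition involves no
inequality and makes sense for complex parameters.

\item \emph{Finite-dimensional reduction.} The cocycle is uniformly hyperbolic
on two circles $\Im x=\pm2s$. Using such a pair of circles to isolate a
finite-dimensional part of an infinite-range equation is a technique that Ge
and Jitomirskaya \cite{GJ1} apply to the Aubry dual eigenvalue equation. We
need it for the linearized conjugacy equation, which has in addition a neutral
direction with small divisors. A Cartan--Serre type argument, truncated at a
continued fraction denominator $q$, gives a holomorphic determinant of size at
most $e^{C\ln^5q}$ that is $O(e^{-cq})$ at degenerate parameters. This works
for every irrational $\alpha$.

\item \emph{Continuation of the critical locus.} The Fourier coefficients of a
periodic discriminant serve as branched coordinates on the complexification of
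$\{h=0\}$. In these coordinates we move along the hypersurface until $Q=1$ and
$P$ has degree $k$. At such a point a recursion shows that the determinant can
be normalized to equal one.
\end{enumerate}

\subsection{Structure of the rest of the paper}

Section~\ref{pre} collects the known results that we use. The continuation is
carried out in Section~\ref{cont} and the reduction in Section~\ref{red}.
Section~\ref{mon} produces monotonic directions at non-degenerate critical
points. The theorems are proved in Section~\ref{fin}.

\section{Preliminaries}\label{pre}

\subsection{Global theory of one-frequency cocycles}

Let $A$ be holomorphic on a strip, with values in $SL(2,\C)$, and let $\alpha$
be irrational. We use the following facts.

\begin{itemize}
\item[(G1)] \cite{A} The function $y\mapsto L_y(A)$ is convex and piecewise
affine, with slopes in $2\pi\Z$. If it is positive and affine near $y$, then
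$A(\cdot+iy)$ is uniformly hyperbolic.

\item[(G2)] \cite{A} Uniform hyperbolicity is open. Where it holds, the stable
and unstable lines are holomorphic in the phase and in holomorphic parameters,
and $L_y$ is pluriharmonic in the parameters. Let $G(x)$ be the traceless
matrix equal to $1$ on the unstable line and to $-1$ on the stable line. Then
$G(x+\alpha)A(x)=A(x)G(x)$, and if $X=A^{-1}\partial_tA$ with $t$ real,
\begin{equation}\label{der}
\partial_tL_y=\frac12\Re\int_\T\tr(GX)(x+iy)\,dx .
\end{equation}

\item[(G3)] \cite{BJ,AJS} The Lyapunov exponent is jointly continuous in the
frequency and the cocycle at every irrational frequency. Rational approximants
are allowed.
\end{itemize}

If $A$ is real, homotopic to a constant and analytically conjugate to a
cocycle of rotations, then it is not critical. Indeed, the angle $\varphi$ of
the rotations is then periodic, and $\Im\int_\T\varphi(x+iy)\,dx=0$ gives
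$L_y=0$ for small $y$.

\subsection{Monotonic families}

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The map
$X\mapsto JX$ identifies traceless matrices with symmetric ones. A family
$A_t$ of real cocycles is \emph{monotonic} if $JA_t^{-1}\partial_tA_t$ is
positive definite everywhere. Equivalently, the argument of $A_t(x)w$ has
positive $t$-derivative for every $w\in\R^2\setminus\{0\}$.

The next statement is the mechanism used in \cite{A}. We recall how it follows
from \cite{AK,AFK}.

\begin{Proposition}\label{kot}
In a real analytic monotonic family of analytic $SL(2,\R)$ cocycles homotopic
to a constant, almost no cocycle is critical.
\end{Proposition}

\begin{proof}
By \cite[Theorem 1.7]{AK}, for almost every $t$ with $L_0(A_t)=0$ the cocycle
$A_t$ is $L^2$-conjugate to rotations. By \cite[Lemma 1.4]{AFK} and the
discussion following it, there is a full measure set $\Theta$, depending only
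on $\alpha$, with this property: an analytic cocycle that is homotopic to a
constant, $L^2$-conjugate to rotations, and has fibered rotation number in
$\Theta$, is analytically conjugate to rotations.

It remains to control the rotation number $\rho(t)$, for which we take a
continuous lift. Work on a compact interval, and let $B$ conjugate $A_{t_0}$
to rotations. In the angular coordinates given by $B$, the map at $t_0$ is a
rigid rotation, and the angular speed in $t$ is at least
$c\|B(x+\alpha)\|^{-2}$. Hence after $n$ steps the lifted orbits of one point
under $A_t$ and $A_{t_0}$ differ by at least
$c|t-t_0|\sum_{j=1}^n\|B(x+j\alpha)\|^{-2}$. Returning to the original
coordinates changes this difference by at most one turn. Therefore
\[
|\rho(t)-\rho(t_0)|\ge c'|t-t_0|\int_\T\|B\|^{-2}.
\]
So the set of such $t_0$ is a countable union of sets on which $\rho$ has a
Lipschitz inverse. Almost all of its points have $\rho(t_0)\in\Theta$ modulo
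one.
\end{proof}

\subsection{Analytic sets and plurisubharmonic functions}

We allow plurisubharmonic functions to be identically $-\infty$. The following
facts are standard \cite{Ch,Kl}.

\begin{itemize}
\item[(P1)] For a holomorphic map between open subsets of $\C^N$, being
isolated in one's fiber is an open condition. Such a point has arbitrarily
small neighborhoods that are mapped properly, with finite fibers, onto a ball.
Closed analytic subsets of such a neighborhood are mapped to analytic sets of
the same dimension.

\item[(P2)] A plurisubharmonic function that is $-\infty$ on a nonempty open
subset of the regular part of an irreducible analytic set is $-\infty$ on the
whole set. (The regular part is connected, and each singular point is the
center of a holomorphic disc that otherwise lies in the regular part.)

\item[(P3)] A plurisubharmonic function on a domain in $\C^n$ is either
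identically $-\infty$ or finite at almost every real point.
\end{itemize}

\section{Continuation of the critical locus}\label{cont}

In Sections \ref{cont}--\ref{mon} we fix $1\le k\le\max\{r,d/2\}$ and
$z_0=(P_0,Q_0)\in\cC_k$. Note that $N\ge3$. Parameters $z=(P,Q)$ now range
over the $N$-dimensional complex affine space spanned by $\cF$.

\subsection{The domain}

Choose $s>0$ and a bounded convex open neighborhood $\cQ$ of the segment
$[Q_0,1]$ in the space of denominators, such that
\[
\Re Q(x)>0\quad(Q\in\overline{\cQ},\ |\Im x|\le5s),\qquad
L_y(z_0)=2\pi k|y|\quad(|y|\le4s).
\]
If $r=0$, then $\cQ=\{1\}$. Put
\[
\cV=\Bigl\{z:\ Q\in\cQ,\ \max_{|y|\le4s}\bigl|L_y(z)-2\pi k|y|\bigr|
<\frac{\pi s}2\Bigr\}.
\]
Define $\cV'$ in the same way, with $\overline{\cQ}$ and a weak inequality.

\begin{Lemma}\label{dom}
The set $\cV$ is open and $\cV'$ is compact. For $z\in\cV'$ and
$s\le\pm y\le3s$, the cocycle $A_z(\cdot+iy)$ is uniformly hyperbolic and
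\[
L_y(z)=h_\pm(z)+2\pi k|y|,
\]
where $h_\pm$ are pluriharmonic on $\cV$. Moreover
$L_y(z)\ge h_\pm(z)\pm2\pi ky$ for all $|y|\le4s$.
\end{Lemma}

\begin{proof}
By (G3), $\cV$ is open and $\cV'$ is closed. For boundedness we use the
argument of Sorets and Spencer \cite{SS}. A nonzero $P$ has no zeros on some
circle $\Im x=y$ with $|y|\le4s$. By compactness of the unit sphere of
$\cP_d$, we have $|u|\ge c\|P\|$ on one such circle. If $c\|P\|\ge2$, this
gives $L_y\ge\ln(c\|P\|-1)$. Hence $P$ is bounded on $\cV'$.

The secant slopes of $L_y$ over $[0,s]$ and $[3s,4s]$ are within $\pi$ of
$2\pi k$. By (G1), both one-sided slopes equal $2\pi k$ at every point of
$[s,3s]$. Also $L_y>0$ there. The same holds for negative $y$, with slope
$-2\pi k$. The remaining claims follow from (G1), (G2) and convexity.
\end{proof}

Locally $h_\pm=\Re w_\pm$ with $w_\pm$ holomorphic and unique up to imaginary
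constants. We set $W=w_++w_-$. The functions $w_\pm$ may be multivalued on
$\cV$, but the local level sets of $W$ are well defined. In the even case,
reversing the orbit gives $L_y=L_{-y}$, and we take $w_-=w_+$.

\begin{Definition}
A point $z_*\in\cV$ is \emph{special} if $z_*=(P_*,1)$ with $P_*\in\cP_k$.
\end{Definition}

At a special point both extreme coefficients $\widehat P_*(\pm k)$ are
nonzero. Otherwise $L_y\le2\pi(k-1)|y|+O(1)$ on one half-line, and by
convexity the slope required by Lemma~\ref{dom} could not occur.

\subsection{Periodic approximations}

Let $p/q$ be a continued fraction approximant of $\alpha$, and let
\[
\Delta_z(x)=\tr\bigl[A_z(x+(q-1)p/q)\cdots A_z(x)\bigr].
\]
This function is $1/q$-periodic, and $QA_z$ is a trigonometric polynomial of
degree at most $d$. We can therefore define holomorphic functions $a_j$ by
\begin{equation}\label{aj}
e^{-q\int_\T\ln Q}\prod_{l=0}^{q-1}Q(x+l/q)\cdot\Delta_z(x)
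=\sum_{|j|\le d}a_j(z)e_{jq}(x).
\end{equation}
In the even case $a_j=a_{-j}$, because the trace is unchanged when the
periodic potential is reversed. The next lemma is a uniform version of the
formula by which quantization is proved in \cite{A}.

\begin{Lemma}\label{trop}
As $q\to\infty$, uniformly in $z\in\cV'$ and $|y|\le4s$,
\[
L_y(z)=\max\Bigl\{0,\ \max_{|j|\le d}
\Bigl(\frac1q\ln|a_j(z)|-2\pi jy\Bigr)\Bigr\}+o(1).
\]
\end{Lemma}

\begin{proof}
The factor in front of $\Delta_z$ in \eqref{aj} is $1+o(1)$ uniformly, since
Riemann sums of $\ln Q$ converge exponentially. By compactness and (G3) it is
enough to consider parameters converging to some $(z,y)$.

Given $\epsilon>0$, unique ergodicity provides $m$ such that the $m$-step
products at $(\alpha,z,y)$ have norm less than $e^{m(L_y(z)+\epsilon)}$ at
every phase. This inequality persists at nearby frequencies and parameters.
Hence $|\Delta|\le e^{q(L_y(z)+2\epsilon)}$ on the relevant circle for large
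$q$, which bounds the maximum from above.

Conversely, the spectral radius of a matrix in $SL(2,\C)$ is at most one plus
the modulus of its trace. So the Lyapunov exponent at frequency $p/q$ is at
most the displayed maximum plus $o(1)$. It converges to $L_y(z)$ by (G3).
\end{proof}

\subsection{Reaching a special point}

Fix one large $q$ for the rest of this section. Set
\[
\Phi(z)=\bigl(Q,\ (a_j(z))_{|j|\ne k}\bigr),\qquad \Psi=(w_+,w_-,\Phi).
\]
In the even case we omit $w_-$ and the $a_j$ with $j<0$. In both cases $\Psi$
is a locally defined map into $\C^N$. Let $\gamma(t)$, $0\le t\le1$,
parametrize affinely the segment from $\Phi(z_0)$ to $(1,0)$, and put
\[
\cK=\{z\in\cV':\ h_+(z)=h_-(z)=0,\ \Phi(z)\in\gamma([0,1])\}.
\]
This set is compact and contains $z_0$.

\begin{Lemma}\label{fini}
If $q$ is large, then $\cK\subset\cV$ and every point of $\cK$ is isolated in
its $\Psi$-fiber. A point $z\in\cK$ with $\Phi(z)=(1,0)$ is special.
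\end{Lemma}

\begin{proof}
Let $z\in\cK$. Lemma~\ref{dom} gives $L_y(z)\ge2\pi k|y|$, with equality at
$y=\pm2s$. By Lemma~\ref{trop} at $y=\pm2s$, we have
$\frac1q\ln|a_{\pm k}(z)|\le o(1)$. For the other indices
$|a_j(z)|\le|a_j(z_0)|$, so Lemma~\ref{trop} at $z_0$ gives
\[
\frac1q\ln|a_j(z)|-2\pi jy\le2\pi k|y|+o(1).
\]
Applying Lemma~\ref{trop} once more, $L_y(z)\le2\pi k|y|+o(1)$. Since
$Q\in[Q_0,1]\subset\cQ$, we get $z\in\cV$ for large $q$.

By (P1), the points of $\cK$ that are not isolated in their fibers form a
compact set. Through each of them passes a nonconstant holomorphic disc lying
in the fiber, and hence in this compact set. The function $|z|^2$ cannot
attain a maximum on such a set, so the set is empty.

Finally, if $Q=1$ and $P$ has degree $m\ge1$, then
$|a_{\pm m}|=|\widehat P(\pm m)|^q$. Thus $\Phi(z)=(1,0)$ forces $m\le k$.
\end{proof}

In particular $W$ is nonconstant near each point of $\cK$. By a \emph{sheet}
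at $z\in\cK$ we mean an irreducible component of the germ of $\{W=W(z)\}$ at
$z$.

\begin{Proposition}\label{reach}
For every sheet $\Gamma$ at $z_0$ there is a special point $z_*$ with the
following property. If a plurisubharmonic function on $\cV$ is identically
$-\infty$ on $\Gamma$, then it equals $-\infty$ at $z_*$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{fini}, (P1) and compactness, there is $\epsilon>0$ such that
every $z\in\cK$ lies in an open set $O\subset\cV$ on which a branch of $\Psi$
is a finite proper map onto a ball $B$, where $B$ contains the
$\epsilon$-neighborhood of $\Psi(z)$.

Suppose that $\Phi(z)=\gamma(t)$ and that a sheet at $z$ is given. Let
$\widetilde\Gamma$ be the irreducible component of $O\cap\{W=W(z)\}$ that
contains it. Then $\Psi(\widetilde\Gamma)$ is an analytic set of dimension
$N-1$ inside a hyperplane section of $B$. It is therefore the whole section.
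Consequently $\widetilde\Gamma$ contains a point $z'$ with
\[
w_\pm(z')=w_\pm(z),\qquad \Phi(z')=\gamma(\min\{t+\epsilon',1\}),
\]
where $\epsilon'>0$ depends only on $\epsilon$ and $\gamma$. We have
$z'\in\cK$. Choose a sheet at $z'$ contained in $\widetilde\Gamma$. By (P2), a
plurisubharmonic function that is $-\infty$ on the first sheet is $-\infty$ on
$\widetilde\Gamma$, and so on the second sheet.

Start from $\Gamma$. After finitely many steps we reach a point with
$\Phi=(1,0)$, which is special.
\end{proof}

\section{Finite-dimensional reduction of the conjugacy equation}\label{red}

Let $\cB_\sigma$ be the Hilbert space of $\mathfrak{sl}(2,\C)$-valued series
$X=\sum\widehat X_me_m$ with norm
\[
\|X\|_\sigma^2=\sum_m|\widehat X_m|^2e^{4\pi\sigma|m|}.
\]
For $z\in\cV$ define
\[
T_zY=A_z^{-1}Y(\cdot+\alpha)A_z,\qquad \delta_zY=T_zY-Y .
\]
Let $\Xi$ be the complex space of all
$\xi=(\dot P,\dot Q)\in\cP_d\times\cP_r$ with $\int_\T\dot Q=0$. We do not
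require $\xi$ to be even, even when $\cF$ is. Put
\begin{equation}\label{Dxi}
D_z\xi=A_z^{-1}\partial_\xi A_z=-\frac{\dot PQ-P\dot Q}{Q^2}\,E_{21},\qquad
E_{21}=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\end{equation}

\begin{Definition}\label{deg}
A point $z\in\cV$ is \emph{degenerate} if some nonzero continuous linear
functional $\nu$ on $\cB_s$ satisfies $\nu(\delta_zY)=\nu(D_z\xi)=0$ for all
$Y\in\cB_{2s}$ and $\xi\in\Xi$. The set of degenerate points is denoted by
$\cD$.
\end{Definition}

The aim of this section is the following.

\begin{Proposition}\label{polar}
For every special point $z_*$ there is a plurisubharmonic function $\psi$ on
$\cV$ with $\psi(z_*)>-\infty$ and $\psi=-\infty$ on $\cD$.
\end{Proposition}

Below $q$ runs over the large continued fraction denominators of $\alpha$, and
$C,c>0$ are independent of $q$ and of $z\in\cV$. The only arithmetic input is
$\|m\alpha\|_{\R/\Z}\ge1/(2q)$ for $0<|m|<q$. It gives
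\begin{equation}\label{div}
|1-e^{2\pi im\alpha}|\ge\frac1q\quad(0<|m|<q),\qquad
|1+e^{2\pi im\alpha}|\ge\frac1q\quad(|m|<q/2).
\end{equation}

\subsection{Smoothing modulo coboundaries}

\begin{Lemma}\label{smooth}
There are operators $\cS_z:\cB_{2s}\to\cB_{3s}$, holomorphic in $z\in\cV$ and
of norm at most $Cq$, such that every $X\in\cB_{2s}$ can be written as
\[
X=\cS_zX+\delta_zY+X',\qquad Y\in\cB_{2s},\quad
\|X'\|_s\le Ce^{-2\pi sq}\|X\|_{2s}.
\]
\end{Lemma}

\begin{proof}
We drop the index $z$. Let $|f|_y$ be the $L^2$ norm on the circle $\Im x=y$.
Let $\Pi_-$ and $\Pi_+$ be the projections onto the modes $m<0$ and $m\ge0$.
Then $|\Pi_-f|_y$ is nondecreasing in $y$ and $|\Pi_+f|_y$ is nonincreasing.
Also $\|\Pi_-f\|_\sigma=|\Pi_-f|_\sigma$ and
$\|\Pi_+f\|_\sigma=|\Pi_+f|_{-\sigma}$.

For constant $X$ take $\cS X=X$. Suppose next that $X=\Pi_-X$, and work on the
circle $\Im x=2s$. The eigenspaces of $\operatorname{ad}G$ split
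$\mathfrak{sl}(2,\C)$ into $\C G$ and two root lines, and $T$ preserves this
splitting. By uniform hyperbolicity on the compact set $\cV'$, the iterates
$T^n$ contract exponentially on sections of one root line, and $T^{-n}$ on
sections of the other. Neumann series therefore invert $\delta$ on the $L^2$
sections of both, boundedly and holomorphically in $z$.

The remaining component of $X$ is $fG$, where $f=\frac12\tr(GX)$. Since
$\delta(gG)=(g(\cdot+\alpha)-g)G$, we can remove the modes $0<|m|<q$ of $f$ by
\eqref{div}. This gives
\begin{equation}\label{line}
X=\delta Z+(f_1+f_2)G,\qquad
|Z|_{2s}\le Cq\|X\|_{2s},\quad |f_i|_{2s}\le C\|X\|_{2s}.
\end{equation}
Here $f_1$ has only modes $m\ge0$, and $f_2$ has only modes $m\le-q$. Put
$Z_\pm=\Pi_\pm Z$ and apply $\Pi_-$ to \eqref{line}:
\[
X=\delta Z_-+\bigl[\Pi_-\delta Z_+-\Pi_+\delta Z_-+\Pi_-(f_1G)\bigr]
+\Pi_-(f_2G).
\]
Let $Y=Z_-$, let $\cS X$ be the bracket, and let $X'$ be the last term. The
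matrices $A^{\pm1}$ are bounded and holomorphic for $|\Im x|\le3s$, and $G$ is
so for $s\le\Im x\le3s$. Hence
\begin{align*}
\|\Pi_-\delta Z_+\|_{3s}&\le C|Z_+|_{3s}\le C|Z|_{2s},&
\|\Pi_+\delta Z_-\|_{3s}&\le C|Z_-|_{-3s}\le C|Z|_{2s},\\
\|\Pi_-(f_1G)\|_{3s}&\le C|f_1|_{3s}\le C|f_1|_{2s},&
\|X'\|_s&\le C|f_2|_s\le Ce^{-2\pi sq}|f_2|_{2s}.
\end{align*}
These are the required bounds. If $X$ has only modes $m>0$, use the circle
$\Im x=-2s$ and reverse the signs of all modes in this argument. Adding the
three cases defines $\cS$.
\end{proof}

\subsection{The equation at a special point}

Fix a special point $z_*$, on which constants may now depend. Put
$K=\lceil\ln^2q\rceil$.

\begin{Lemma}\label{solve}
Every traceless matrix trigonometric polynomial $X$ of degree at most $K$ can
be written as $X=\delta_{z_*}Y+D_{z_*}\xi$, where $Y$ is a trigonometric
polynomial, $\xi\in\Xi$, and
\[
\|Y\|_{2s}+|\xi|\le q^{CK}\|X\|_{2s}.
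\]
\end{Lemma}

\begin{proof}
Write $u=P_*$ and $f^+=f(\cdot+\alpha)$. For
$Y=\left(\begin{smallmatrix}a&b\\g&-a\end{smallmatrix}\right)$, direct
multiplication gives
\[
(\delta Y)_{11}=ug^+-a^+-a,\quad(\delta Y)_{12}=-g^+-b,\quad
(\delta Y)_{21}=u^2g^+-2ua^+-b^+-g .
\]
First take $g=0$ and $b=-X_{12}$, and solve $a^++a=-X_{11}$. By \eqref{div},
this reduces $X$ to $fE_{21}$ with $f\in\cP_{K+k}$, at the cost of a factor
$Cq$ in the coefficients.

Next take $g^+=e_m$ and $b=-e_m$, and solve $a^++a=ue_m$. Then
$\delta Y=\varphi_mE_{21}$, where
\[
\varphi_m=u(a-a^+)+2i\sin(2\pi m\alpha)\,e_m .
\]
The modes of $\varphi_m$ lie in $[m-2k,m+2k]$, and its extreme coefficients
are
\[
\widehat\varphi_m(m\pm2k)=\widehat u(\pm k)^2\,
\frac{1-e^{2\pi i(m\pm k)\alpha}}{1+e^{2\pi i(m\pm k)\alpha}} .
\]
For $1\le m\le K$, the top coefficient has modulus at least $c/q$, and all
coefficients of $\varphi_m$ and $Y$ are at most $Cq$. So a highest mode $j>2k$
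of $f$ can be removed with $\varphi_{j-2k}$, and no mode below $-2k$ is
created. A lowest mode $j<-2k$ is removed with $\varphi_{j+2k}$ in the same
way. Each step multiplies the sum of the moduli of the coefficients by at most
$Cq^2$. After at most $2K$ steps we have $f\in\cP_{2k}$.

At $z_*$, formula \eqref{Dxi} reads $D_{z_*}\xi=-(\dot P-u\dot Q)E_{21}$. The
functions $\dot P$ fill $\cP_d$, which contains $\cP_k$. Since
$\widehat u(\pm k)\ne0$, the products $ue_m$ with $1\le|m|\le r$ supply in turn
all modes up to $k+r$. Thus $\dot P-u\dot Q$ ranges over
$\cP_{\max\{d,k+r\}}$. This space contains $\cP_{2k}$, because
$k\le\max\{r,d/2\}$.
\end{proof}

\begin{Remark}
The last sentence of the proof is the reason for the restriction on $k$ in
Theorem~\ref{t4}.
\end{Remark}

\subsection{Proof of Proposition \ref{polar}}

Let $\Pi$ be the projection onto the modes $|m|\le K$, and let $\Pi'=1-\Pi$.
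By Lemma~\ref{smooth}, the norm of $\Pi'\cS_z$ on $\cB_{2s}$ is at most
$Cqe^{-2\pi sK}\le1/2$ for large $q$. Define
\[
\Lambda_z=\Pi+\Pi\cS_z(1-\Pi'\cS_z)^{-1}\Pi' .
\]
This operator is holomorphic in $z$, has norm at most $Cq$, and maps
$\cB_{2s}$ into the range of $\Pi$, on which it is the identity. With
$\widetilde X=(1-\Pi'\cS_z)^{-1}\Pi'X$ we have
$X-\Lambda_zX=\widetilde X-\cS_z\widetilde X$. So if $z\in\cD$ and $\nu$ is as
in Definition~\ref{deg}, Lemma~\ref{smooth} gives
\begin{equation}\label{approx}
|\nu(X-\Lambda_zX)|\le C\|\nu\|e^{-2\pi sq}\|X\|_{2s}.
\end{equation}

Let $X_1,\dots,X_n$, $n=3(2K+1)$, be an orthonormal basis of the range of
$\Pi$ in $\cB_{2s}$. Write $X_i=\delta_{z_*}Y_i+D_{z_*}\xi_i$ as in
Lemma~\ref{solve}. Let $M(z)$ be the $n\times n$ matrix whose $i$-th column is
\[
\Lambda_z(\delta_zY_i+D_z\xi_i)
\]
in this basis, and put $F_q=\det M$. Then $F_q$ is holomorphic on $\cV$, we
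have $M(z_*)=I$, and $\|M(z)\|\le q^{CK}$. Hence
\begin{equation}\label{Fq}
F_q(z_*)=1,\qquad \ln|F_q|\le C\ln^5q\quad\text{on }\cV .
\end{equation}

Now let $z\in\cD$. The row vector $(\nu(X_1),\dots,\nu(X_n))$ has norm bounded
below as $q\to\infty$, since trigonometric polynomials are dense in $\cB_s$.
By \eqref{approx}, its product with $M(z)$ has norm at most
$\|\nu\|e^{-2\pi sq}q^{CK}$. This bounds the smallest singular value of
$M(z)$, and the others are at most $q^{CK}$. Therefore
\begin{equation}\label{small}
|F_q(z)|\le e^{-\pi sq}\qquad\text{for all large $q$, depending on $z$.}
\end{equation}
With $C$ as in \eqref{Fq}, sum over all large denominators:
\[
\psi=\sum_q\frac1q\bigl(\ln|F_q|-C\ln^5q\bigr).
\]
The terms are plurisubharmonic and nonpositive, so $\psi$ is plurisubharmonic.
Denominators grow at least geometrically, so $\psi(z_*)>-\infty$. By
\eqref{small}, $\psi=-\infty$ on $\cD$. \qed

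\section{Invariant measures and monotonic directions}\label{mon}

In this section $z\in\cC_k\cap\cV$, and we write $A,T,\delta,D$ for the
objects at $z$. At real parameters $h_+=h_-$, and we call this function $h$.
The slope of $L_y(z)$ is $2\pi k$ both at $0^+$ and on $[s,3s]$. Hence
$L_y(z)=2\pi k|y|$ for $|y|\le3s$, and in particular
\begin{equation}\label{inh}
\cC_k\cap\cV\subset\{h=0\}.
\end{equation}
By (G1) and (G2), $G$ is holomorphic on $0<|\Im x|\le3s$, and
$G(\bar x)=\overline{G(x)}$. For $0<y<s$ put
\[
\ell(X)=\frac14\sum_\pm\int_\T\tr(GX)(x\pm iy)\,dx .
\]
This functional is independent of $y$ and continuous on $\cB_s$. It vanishes
on coboundaries, because $TG=G$. By \eqref{der}, $dh(\xi)=\ell(D\xi)$ for real
$\xi\in\Xi$. Here $h$ is regarded as a function on a neighborhood of $z$ in
the full family $\cR_{d,r}$.

\begin{Definition}
An \emph{invariant measure} is a functional
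$\mu(X)=\int_\T\tr(JX\,d\mathbf M)$, where $\mathbf M$ is a finite measure with
values in real positive semidefinite matrices, such that $\mu\circ\delta=0$.
\end{Definition}

Invariance says that the rotation by $\alpha$ sends $A\mathbf MA^{\top}$ to
$\mathbf M$. So a nonzero invariant measure has full support.

\subsection{Indefiniteness}

The following is Avila's indefiniteness of the derivative \cite{A}. We include
a short proof in the form that we need.

\begin{Lemma}\label{indef}
We have $\ell\ne0$, and no nonzero multiple of $\ell$ is an invariant measure.
\end{Lemma}

\begin{proof}
Suppose that $\pm\ell$ is an invariant measure, possibly zero. On
$0<\Im x\le3s$ put $U=\pm GJ^{-1}=U_1+iU_2$, with $U_1,U_2$ real. The matrix
$U$ is symmetric and $\det U=-1$. Thus
\begin{equation}\label{detU}
\det U_2=1+\det U_1,\qquad \tr(U_1\adj U_2)=0 .
\end{equation}
After rescaling $\mathbf M$ by a positive constant, the assumption reads
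\begin{equation}\label{four}
\widehat{\mathbf M}_m=\tfrac12\bigl(\widehat U_m+\overline{\widehat U_{-m}}\bigr).
\end{equation}
Let $\mathsf P_y$ be the Poisson kernel. For $m\ge0$, the $m$-th Fourier
coefficient of $U_1(\cdot+iy)-\mathsf P_y*\mathbf M$ is
$\overline{\widehat U_{-m}}\sinh(2\pi my)$, and
$\widehat U_{-m}=O(e^{-6\pi sm})$. Hence
\begin{equation}\label{poi}
U_1(\cdot+iy)=\mathsf P_y*\mathbf M+O(y).
\end{equation}
In particular $U_1\ge-Cy$, so $\det U_1\ge-Cy\|U_1\|$.

Choose $x_0\in\T$ that is not an atom of $\mathbf M$. Then
$y\|U_1(x+iy)\|\to0$ as $x+iy\to x_0$. By \eqref{detU}, $U_2$ is definite on a
small half-disc centered at $x_0$. There $f=1+\tr U$ takes values in a
quadrant, so
\[
|f|^{3/2}\le C\,\Re\bigl[(e^{\pm i\pi/4}f)^{3/2}\bigr]
\]
for a suitable sign. The right side is a positive harmonic function. Therefore
$f(\cdot+iy)$ is bounded in $L^{3/2}(I)$ as $y\to0$, for a small interval
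$I\ni x_0$. By \eqref{poi}, $\mathbf M$ is absolutely continuous on $I$.

By Fatou's theorem, $U_1$ and $U_2$ have finite boundary values almost
everywhere on $I$, and that of $U_1$ is the density of $\mathbf M$. At such a
point $U_1\ge0$, so $U_2$ is definite by the first identity in \eqref{detU}.
The second identity then forces $U_1=0$. Thus $\mathbf M$ vanishes on $I$, and
by invariance $\mathbf M=0$.

Now \eqref{four} shows that $G$ extends holomorphically across $\T$ and is
purely imaginary there. Then $iJG$ is a real analytic, definite, invariant
quadratic form. Its square root, after a choice of sign, conjugates $A$
analytically to rotations. This is impossible, as $A$ is critical and
homotopic to a constant.
\end{proof}

\subsection{Non-degenerate critical points}

\begin{Proposition}\label{null}
If $z\in(\cC_k\cap\cV)\setminus\cD$, then $\cC_k$ has zero
$(N-1)$-dimensional measure in a neighborhood of $z$.
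\end{Proposition}

\begin{proof}
We have $dh\ne0$ on the real vectors of $\Xi$. Otherwise $\nu=\ell$, which is
nonzero by Lemma~\ref{indef}, would make $z$ degenerate.

We claim that there are a real $\xi\in\Xi$ and a real analytic $Y$ with
\begin{equation}\label{pos}
dh(\xi)=0,\qquad J(D\xi+\delta Y)>0\quad\text{on }\T .
\end{equation}
Consider the subspace of $C(\T,\mathfrak{sl}(2,\R))$ formed by the functions
$D\xi+\delta Y$, where $dh(\xi)=0$ and $Y$ is a real trigonometric polynomial.
If the claim fails, this subspace misses the open convex cone $\{X:JX>0\}$. By
the Hahn--Banach and Riesz theorems, there is a nonzero invariant measure
$\mu$ with $\mu(D\xi)=0$ whenever $dh(\xi)=0$. So $\mu\circ D=c\,dh$ for some
real $c$. The functional $\nu=\mu-c\ell$ is nonzero by Lemma~\ref{indef}. It
is continuous on $\cB_s$ and annihilates the ranges of $\delta$ and $D$. Then
$z\in\cD$, a contradiction.

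If $\cF$ is the even family, we must arrange that $\xi$ is even. Put
\[
R=\begin{pmatrix}1&0\\u&-1\end{pmatrix},\qquad
(\iota X)(x)=-R(x)X(-x)R(x).
\]
One checks that $R^2=I$ and $A(x)^{-1}R(x+\alpha)=R(x)A(x+\alpha)$. Since $u$
is even, it follows that
\[
\iota T=T^{-1}\iota,\qquad J\,\iota X=R^{\top}\bigl(JX(-\cdot)\bigr)R,\qquad
\iota(fE_{21})=f(-\cdot)E_{21}.
\]
Thus $\iota$ preserves coboundaries and positivity, and it sends $D\xi$ to
$D(\xi(-\cdot))$. Also $h$ is invariant under reflection of $u$, so $dh$
vanishes on odd vectors and is nonzero on even ones. Adding \eqref{pos} to its
image under $\iota$ makes $\xi$ even.

In either case, $\{h=0\}$ is a real analytic hypersurface of $\cF$ near $z$,
and $\xi$ is tangent to it. Positivity is an open condition, so we may assume
$\xi\ne0$. Choose an analytic parametrization $z(t,\tau)$ of the hypersurface,
with $t\in\R$, $\tau\in\R^{N-2}$, $z(0,0)=z$ and $\partial_tz(0,0)=\xi$. Put
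\[
A_{t,\tau}(x)=e^{tY(x+\alpha)}A_{z(t,\tau)}(x)e^{-tY(x)} .
\]
At the origin $A_{t,\tau}^{-1}\partial_tA_{t,\tau}=D\xi+\delta Y$. Hence for
every small $\tau$ the family is monotonic for small $t$. Analytic conjugacy
preserves criticality. Proposition~\ref{kot}, Fubini's theorem and \eqref{inh}
complete the proof.
\end{proof}

\section{Acriticality: proofs of the main results}\label{fin}

\subsection{Proof of Theorem \ref{t4}}

It suffices to show that $\cC_k$ is null near each of its points $z_0$. We use
the objects of Sections \ref{cont}--\ref{mon}. By Proposition~\ref{null} and a
countable covering, $(\cC_k\cap\cV)\setminus\cD$ is null. It remains to treat
$\cC_k\cap\cD$ near $z_0$.

Let $\bar z$ be the complex conjugate of $z$ with respect to $\cF$. Then
$L_y(\bar z)=L_{-y}(z)$. Normalizing $w_\pm(z_0)=0$, we obtain
$w_-(z)=\overline{w_+(\bar z)}$, and so $W=2h$ at real points near $z_0$. By
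\eqref{inh}, $\cC_k$ lies locally in the conjugation-invariant complex
hypersurface $\{W=0\}$. Near $z_0$ this hypersurface is a finite union of
sheets, for which we choose irreducible representatives.

Let $\Gamma$ be one of them. Take the special point $z_*$ of
Proposition~\ref{reach}, and then the function $\psi$ of
Proposition~\ref{polar}. Since $\psi(z_*)>-\infty$, the function $\psi$ is not
identically $-\infty$ on $\Gamma$. By (P2), it is not identically $-\infty$ on
any nonempty open subset of the regular part of $\Gamma$.

Near a real regular point, $\{W=0\}$ is the complexification of a real
analytic hypersurface of $\cF$. By (P3), $\psi$ is finite almost everywhere on
that real hypersurface, so $\cD$ meets it in a null set. The singular locus of
$\{W=0\}$ has complex dimension at most $N-2$, so its real points have
dimension at most $N-2$. Hence $\cC_k\cap\cD$ is null near $z_0$. \qed

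\subsection{Proof of Theorem \ref{t3}}

The set of $(P,Q)\in\cF$ having a critical energy of acceleration $k$ is the
image of $\cC_k\times\R$ under the smooth map $((P',Q),E)\mapsto(EQ-P',Q)$.
If $k\le\max\{r,d/2\}$, then $\cC_k\times\R$ has zero $N$-dimensional measure
by Theorem~\ref{t4}, and so does its image.

For larger $k$ we argue as in the explicit models. Let $\widetilde L_y$ be the
Lyapunov exponent, on the circle $\Im x=y$, of the entire cocycle
\[
\widetilde A=\begin{pmatrix}EQ-P&-Q\\Q&0\end{pmatrix}.
\]
For small $y$ it differs from the exponent of the Schr\"odinger cocycle by the
constant $\int_\T\ln Q$. It is convex on $\R$ and is at most $2\pi d|y|+O(1)$.
Hence $k\le d$ always.

Suppose that $k=d>r$ and that $E$ is critical. Then convexity forces
\[
\widetilde L_y=\int_\T\ln Q+2\pi dy\qquad(y\ge0).
\]
As $\Im x\to+\infty$, the matrix $e_d(x)\widetilde A(x)$ tends uniformly to
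$\operatorname{diag}(-\widehat P(-d),0)$. Therefore
$\widetilde L_y-2\pi dy\to\ln|\widehat P(-d)|$, and
\[
\ln|\widehat P(-d)|=\int_\T\ln Q .
\]
This equation does not involve $E$, and it defines a null subset of $\cF$.
\qed

\subsection{Proofs of Theorems \ref{t1}, \ref{t2} and Corollary \ref{c1}}

No integer $k$ satisfies the inequalities of Theorem~\ref{t3} when $r=d$, or
when $(d,r)=(2,0)$. Multiplying $P$ and $Q$ by the same positive number does
not change the potential, and adding a constant to the potential only shifts
the energy. This gives Theorems \ref{t1} and \ref{t2}, with \eqref{SE}
corresponding to $\cR^{\ev}_{2,0}$.

The subcritical and the supercritical energies form relatively open subsets
$\Sigma_-$ and $\Sigma_+$ of the spectrum \cite{A}. For an acritical operator
they cover the spectrum, so both are compact. For almost every $\theta$, the
spectrum is purely absolutely continuous on $\Sigma_-$ by the almost
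reducibility theorem \cite{A2,A3}. For Diophantine $\alpha$ and almost every
$\theta$, Anderson localization on $\Sigma_+$ holds by
\cite[Theorem 1.1]{GJ2}. This proves Corollary~\ref{c1}. \qed

\end{document}
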